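\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbf E}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{sp}

\title{Localization and Cantor spectrum for quasiperiodic Schr\"odinger operators with smooth sampling functions having any number of critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quasiperiodic operators $H=\eps\Delta+V$ whose sampling function $v\in C^m(\T)$ takes no value more than $m$ times, counted with multiplicity. Every smooth function without flat critical points is of this kind for some $m$. For each frequency with $\beta(\alpha)<\infty$ and all small $\eps$, we prove that the spectrum is a Cantor set and that the Lyapunov exponent is at least $|\log\eps|-C$. Almost-sure Anderson localization holds at almost every frequency, at each frequency for almost every $v$, and with no exclusion when $m=2$. The regularity is needed: a $C^3$ Morse function with four critical points can produce absolutely continuous spectrum for arbitrarily small $\eps$.
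\end{abstract}

\tableofcontents

\section{Introduction and main results}

Given a continuous real function $v$ on $\T=\R/\Z$, an irrational frequency $\alpha$, a phase $\theta$ and $\eps>0$, let $H(\theta)$ act on $\ell^2(\Z)$ by
\[
(H(\theta)\psi)(n)=\eps\bigl(\psi(n+1)+\psi(n-1)\bigr)+v(\theta+n\alpha)\psi(n).
\]
We write $\Sigma$ for its spectrum, which does not depend on $\theta$, and $L(E)$ for the Lyapunov exponent. \emph{Anderson localization} means pure point spectrum with exponentially decaying eigenfunctions.

Forman and VandenBoom \cite{FV} proved Cantor spectrum and almost-sure localization for Diophantine $\alpha$, small $\eps$ and \emph{cosine-like} $v$, that is, $v\in C^2$ with exactly two critical points, both nondegenerate. We show that the number of critical points can be arbitrary, provided the number of derivatives grows with it.

Say that $v\in C^m(\T)$ has \emph{valence at most $m$} if, for each $E$, the function $v-E$ has at most $m$ zeros counted with multiplicity. A zero at which the first $m$ derivatives vanish counts as $m+1$. Valence at most $2$ means exactly cosine-like. By Rolle's theorem, a $C^m$ Morse function with at most $m$ critical points has valence at most $m$. So does any $C^\infty$ function without flat critical points, for some $m$. For $B>0$ let
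\[
\mathcal F_B=\{\alpha\in\T:\ \|n\alpha\|\ge e^{-B|n|}\text{ for all }n\neq0\}.
\]
The union of these sets consists of all irrationals with $\beta(\alpha):=\limsup_n(-\frac1n\log\|n\alpha\|)<\infty$.

\begin{mainthm}
Let $m\ge2$, let $v_0\in C^m(\T)$ have valence at most $m$, and let $B>0$. There are an open $C^m$-neighborhood $\mathcal U$ of $v_0$ and constants $\eps_0,C>0$ such that the following hold for $0<\eps<\eps_0$.
\begin{enumerate}
\item For all $v\in\mathcal U$ and $\alpha\in\mathcal F_B$, the spectrum $\Sigma$ is a Cantor set, and $L(E)\ge|\log\eps|-C$ for every $E$.
\item $H(\theta)$ is Anderson localized for almost every $\theta$ in each of these cases:
\begin{enumerate}
\item $m=2$, every $v\in\mathcal U$ and every $\alpha\in\mathcal F_B$;
\item any $m$, every $v\in\mathcal U$ and almost every $\alpha\in\mathcal F_B$;
\item any $m$, every $\alpha\in\mathcal F_B$ and almost every $v\in\mathcal U$.
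\end{enumerate}
\end{enumerate}
\end{mainthm}

In (c), ``almost every'' refers to prevalence \cite{HuSaYo}: the exceptional $v$ lie in a Borel set whose translates are all null for one compactly supported probability measure on $C^m$.

The condition $\beta(\alpha)<\infty$ is optimal for localization, since there are no eigenvalues when $\beta(\alpha)=\infty$ \cite{Gor}. The next theorem addresses the regularity. Call $H$ \emph{partly delocalized} if $L$ vanishes somewhere and $H(\theta)$ has absolutely continuous spectrum for almost every $\theta$.

\begin{thm}\label{t:sharp}
Suppose $\|n\alpha\|\ge\gamma|n|^{-\tau}$ for all $n\ne0$, where $\gamma>0$ and $\tau>1$.
\begin{enumerate}
\item For each even $m\ge4$ there are a $C^\infty$ Morse function $v_0$ with $m$ critical points and $C^\infty$ functions $v_\eps\to v_0$ in $C^{m-1}$ such that, for all small $\eps$, the operator with data $(v_\eps,\eps)$ is partly delocalized.
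\item If $\tau<5/4$, there is a single $C^3$ Morse function $v$ with four critical points for which $H$ is partly delocalized along a sequence $\eps_j\to0$.
\end{enumerate}
\end{thm}

Thus the theorem of \cite{FV} becomes false if ``cosine-like'' is replaced by ``$C^2$ Morse'', and the neighborhood in the Main Theorem cannot be taken in $C^{m-1}$.

\subsection{What this paper accomplishes}

\subsubsection{Removing the cosine-like hypothesis}
The smooth theory begins with Sinai \cite{Sin} and Fr\"ohlich--Spencer--Wittwer \cite{FSW}. It continues with Wang--Zhang \cite{WZ1,WZ2}, Forman--VandenBoom \cite{FV}, Cao--Shi--Zhang on $\Z^d$ \cite{CSZ1}, and Ge--Wang--Xu on the opening of all gaps \cite{GWX}. All of these treat cosine-like $v$, and the survey \cite{MJ} singles out the removal of that hypothesis as a serious challenge. Earlier results on positivity of $L$ for more general smooth $v$ discard some frequencies and energies \cite{Bj} or vary the potential \cite{Chan}.

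Much more is known under stronger regularity. For Gevrey functions with transversality conditions, Eliasson \cite{El} proved pure point spectrum, and Klein \cite{Kl} proved positivity of $L$ and localization for almost every Diophantine frequency. For analytic $v$, localization at a fixed Diophantine frequency is due to Cao--Shi--Zhang \cite{CSZ2}. Cantor spectrum for analytic $v$ with $L>0$ is due to Goldstein--Schlag \cite{GS2} for almost every frequency, to Ge--Jitomirskaya--You \cite{GJY} for all irrational frequencies, and, by another method, to Han--Schlag--Yang \cite{HSY} for Diophantine ones. To our knowledge, parts 1 and 2(b) are new even for $C^\infty$ Morse functions.

\subsubsection{Reaching all frequencies with finite $\beta$}
For $m=2$, parts 1 and 2(a) contain the theorem of \cite{FV} and extend it from Diophantine frequencies to all $\alpha$ with $\beta(\alpha)<\infty$. Positivity of $L$ for cosine-like $v$ and weakly Liouville frequencies is due to Liang--Kung \cite{LK}.

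\subsubsection{What is not proved}
For $m\ge4$ we do not prove localization for \emph{every} pair $(v,\alpha)$. Two resonant eigenvalue curves may then run parallel, and we need a parameter to separate them. We do not know whether this is an actual obstruction. Theorem \ref{t:sharp} also leaves open whether Cantor spectrum can fail below $C^m$.

\subsection{Idea of the proof}

In \cite{FV} one follows each Rellich function (parametrized eigenvalue) through the scales and shows that it stays cosine-like. We follow a single integer $\nu_s(E)$ instead. It is the number of approximate zeros in $\theta$ of a long transfer matrix, counted modulo the rotation and with multiplicity, and it plays the role of twice Avila's acceleration \cite{Av}.

Orders of vanishing add under products, which is also the basis of \cite{El}. The new point is that the \emph{total} order never increases from one scale to the next. It therefore stays at most $m$, and $m$ derivatives suffice at all scales. We prove this by descent: $m+1$ zeros at one scale produce $m+1$ zeros at a smaller scale, and eventually $m+1$ zeros of $v-E$.

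For Cantor spectrum we follow the outline of \cite{GS2,HSY}. We pass to energies where the zero count is minimal, choose intervals by a pigeonhole argument on annuli, and make two Rellich functions of opposite slopes cross. Analyticity is replaced by the observation that a local extremum of a Rellich function is one more zero. Localization rests on a Sard-type estimate for slopes.

\subsubsection{A brief roadmap of the paper}
Section 2 defines $\nu_s$, and Section 3 bounds it and estimates $L$. Section 4 studies slopes. Section 5 completes the proof of the Main Theorem, and Section 6 proves Theorem \ref{t:sharp}. Two standard lemmas are proved in the appendix.

\subsection{Notation and preliminaries}

Until Section 6, $v\in\mathcal U$ and $\alpha\in\mathcal F_B$. After rescaling $H$ we may assume $\|v^{(j)}\|_\infty<1/8$ for $0\le j\le m$ and $\eps<1/16$. We consider only $|E|\le1/2$; the bound on $L$ extends to other energies by the Thouless formula.

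For small $\mathcal U$, Rolle's theorem and compactness show that each $v\in\mathcal U$ has valence at most $m$ and that $\max_{1\le j\le m}|v^{(j)}|\ge c>0$. The usual sublevel estimate then gives:
\begin{equation}\label{sublevel}
\{|v-E|\le e^{-u}\}\text{ is covered by $m$ arcs of length at most }Ce^{-u/m}.
\end{equation}

Put $\lambda=|\log\eps|$. We use a large constant $K$ depending only on $m$, on which finitely many lower bounds will be imposed. Constants $C$ and $O(\cdot)$ may depend on $v_0,m,B,K$. When working at a scale $s\ge1/8$ we write $a\lesssim b$ for $a\le e^{O(s)}b$. Since $\eps_0$ is chosen last, such a factor is smaller than $\eps^{-cs}$ for any given $c=c(m)>0$. Note that $\|n\alpha\|\gtrsim1$ for $0<|n|=O(s)$.

For an interval $\Lambda=[a,b]\subset\Z$, let $H^\Lambda$ be the Dirichlet restriction and $P_\Lambda=\det(H^\Lambda-E)$. The eigenvalues of $H^\Lambda$ are simple, so they form $C^2$ \emph{Rellich functions} $\bE_1<\bE_2<\cdots$ of $\theta$. The \emph{slope} of a unit vector $\psi$ is $\langle\psi,V'\psi\rangle$, where $V'=\partial_\theta H$. The slope of the $j$-th eigenvector is $\bE_j'$. Since $\|H^\Lambda-E\|\le1$, we have $|P_\Lambda|\le\dist(E,\spec H^\Lambda)\le1$. For $x\le y$ in $\Lambda$, Cramer's rule gives
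\begin{equation}\label{cramer}
|(H^\Lambda-E)^{-1}(x,y)|=\eps^{y-x}|P_{[a,x-1]}P_{[y+1,b]}|/|P_\Lambda| .
\end{equation}
We normalize the transfer matrices as
\begin{equation}\label{transfer}
A_\Lambda(\theta,E)=\prod_{n=b}^{a}\begin{pmatrix}v(\theta+n\alpha)-E&-\eps\\ \eps&0\end{pmatrix}
=\begin{pmatrix}P_{[a,b]}&-\eps P_{[a+1,b]}\\ \eps P_{[a,b-1]}&-\eps^2P_{[a+1,b-1]}\end{pmatrix}.
\end{equation}
Then $\det A_\Lambda=\eps^{2|\Lambda|}$, and $\|\partial_\theta^i\partial_E^jA_\Lambda\|\le|\Lambda|^{i+j}$ for $i\le m$. The \emph{defect}
\[
D(\Lambda)=-\log\|A_\Lambda\|\in[0,\lambda|\Lambda|]
\]
increases with $\Lambda$, and $L(E)=\lambda-\lim_n\frac1n\int D([0,n))\,d\theta$.

For $2\times2$ matrices $X,W,Y$, rows $\xi,\xi'$ and columns $\zeta,\zeta'$, the Cauchy--Binet formula reads
\begin{equation}\label{binet}
(\xi XWY\zeta)(\xi'W\zeta')-(\xi XW\zeta')(\xi'WY\zeta)=\det(\xi X,\xi')\,\det W\,\det(Y\zeta,\zeta').
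\end{equation}
It underlies our use of the avalanche principle \cite{GS1}. Taking suprema over unit vectors,
\begin{equation}\label{binetnorm}
\|XWY\|\,\|W\|\ge\|XW\|\,\|WY\|-|\det W|\,\|X\|\,\|Y\|.
\end{equation}

Finally, we need a count of visits to small arcs.

\begin{lem}\label{l:count}
Let $u$ range over the numbers $2^ju_0\le T$, where $j\ge0$ and $u_0\ge1$. Let $I_u$ be arcs with $|I_u|\le Ce^{-u/(16m)}$. Then for every interval $\Lambda$ and phase $\theta$,
\[
\sum_u u\,\#\{n\in\Lambda:\theta+n\alpha\in I_u\}\le2T+O(|\Lambda|).
\]
\end{lem}

\section{Resonance via divided differences}

For a multiset $\bx$ of $j+1\le m+1$ real nodes, let $F[\bx]$ be the divided difference of $F\in C^m$ in the phase variable. It is an average of $F^{(j)}/j!$ over the convex hull of $\bx$. We use the recursion
\begin{equation}\label{recursion}
F[\bx]=\frac{F[\bx\setminus\{x\}]-F[\bx\setminus\{x'\}]}{x'-x}\qquad(x\ne x'\in\bx)
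\end{equation}
and the Leibniz rule $(FG)[x_0,\dots,x_j]=\sum_iF[x_0,\dots,x_i]\,G[x_i,\dots,x_j]$.

\begin{defn}
Let $k\le m+1$. A tuple $(z_1,\dots,z_k)\in\T^k$ is \emph{$(N,\delta)$-null} at $E$ if
\[
\|A_\Lambda[x_i:i\in S]\|\le\delta|\Lambda|^{m+1}
\]
for every nonempty $S\subset\{1,\dots,k\}$, all integers $n_i$ and reals $x_i\equiv z_i-n_i\alpha \pmod 1$, and every interval $\Lambda$ containing the intervals $[n_i-N,n_i+N]$, $i\in S$. We let $\nu_s(E)$ be the largest $k\le m+1$ for which there is a $(Ks,\eps^s)$-null $k$-tuple at $E$.
\end{defn}

Nullity is preserved when $N$ or $\delta$ increases. A tuple that is $(N,\delta)$-null at $E$ is $(N,\delta+|E-E'|)$-null at $E'$. The next lemma builds null tuples from separated pieces.

\begin{lem}\label{l:assemble}
Let $\bx_1,\dots,\bx_p$ be multisets of reals, each of diameter at most $1/4$, with at most $m+1$ elements in total. Let $0\in\Lambda_a\subset[-N,N]$ be intervals and $0<\rho\le1/4$. Suppose that
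\begin{enumerate}
\item[(i)] $\|A_{\Lambda_a}[\by]\|\le\delta$ for every nonempty $\by\subset\bx_a$;
\item[(ii)] the sets $\bx_a+n\alpha\subset\T$, indexed by the pairs $(a,n)$ with $n\in\Lambda_a$, are at mutual distance at least $\rho$.
\end{enumerate}
Then the elements of $\bx_1,\dots,\bx_p$ form an $(N,C\delta\rho^{-m})$-null tuple.
\end{lem}

\begin{proof}
Fix $S,n_i,x_i,\Lambda$ as in the definition. Apply \eqref{recursion} whenever two nodes are at least $\rho$ apart. At the cost of a factor $(2/\rho)^m$, we may thus assume that all nodes are less than $\rho$ apart.

Group together the nodes that come from the same $\bx_a$ with the same shift $n$, and attach the interval $n+\Lambda_a$ to that group. A site common to the intervals of two groups would violate (ii). Hence $A_\Lambda$ is a product of boundedly many factors, among them the transfer matrices $F_1,\dots,F_q$ of these disjoint intervals, numbered as they occur in the product.

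List the nodes group by group in the same order, and expand by the Leibniz rule. In each term, the factors receive successive strings of nodes. Take the first $i$ for which the string of $F_i$ ends in one of the first $i$ groups. This string begins after group $i-1$, so it lies within group $i$. By (i), that factor has norm at most $\delta$. The other factors contribute at most $|\Lambda|^m$.
\end{proof}

\begin{cor}\label{c:cover}
Let $s\ge1/8$, $\nu_s(E)\le m$, $h\le Ks$ and $\rho=\eps^{s/(2m)}$. Put
\[
\mathcal B=\{\theta:\|A_{[-h,h]}(\theta,E)\|\le\eps^{2s}\}.
\]
\begin{enumerate}
\item Among any $m+1$ points of $\mathcal B$, two satisfy $\|\theta-\theta'-n\alpha\|<\rho$ for some $|n|\le2h$.
\item There are $m$ arcs of length $2\rho$ whose translates by $n\alpha$, $|n|\le 2h$, cover $\mathcal B$.
\item In any interval of length at most $K^3s$, the integers $x$ with $\theta+x\alpha\in\mathcal B$ are covered by $m$ intervals of $4h+1$ sites each.
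\end{enumerate}
\end{cor}

\begin{proof}
If 1 failed, Lemma \ref{l:assemble} would give a $(Ks,C\eps^{3s/2})$-null $(m+1)$-tuple. For 2, center the arcs at a maximal family of points of $\mathcal B$ of which no two are related as in 1. For 3, note that an orbit segment of length $O(s)$ visits each arc at most once.
\end{proof}

\section{Multiscale spectral analysis}

\subsection{Preparing the induction}

A \emph{block} of length $\ell$ is an interval $[x,x+\ell)$ with $x\in\ell\Z$. A \emph{double block} is a union of two adjacent blocks. The following estimate says that a stretch without deep resonances has small defect, with no loss accumulating over the scales.

\begin{lem}\label{l:defect}
Let $\ell$ be a power of $2$, and suppose $\nu_s(E)\le m$ for $1/8\le s\le\ell$. Let $\Lambda$ be a union of at least two consecutive blocks of length $\ell$. If each double block in $\Lambda$ has defect at most $t\le\lambda\ell/2$, then
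\[
D(\Lambda)\le100mt+O(|\Lambda|).
\]
\end{lem}

\begin{proof}
Put $d_h(x)=D([x-h,x+h))-D([x-h,x))$. Suppose $W_0,W_1,\dots$ are consecutive blocks of length $h$ whose double blocks have defect at most $\lambda h/2$. Let $r_j$ be the ratio of the norms of the transfer matrices of $W_0\cup\dots\cup W_j$ and $W_0\cup\dots\cup W_{j-1}$. By \eqref{binetnorm},
\[
r_{j+1}\|A_{W_j}\|\ge\|A_{W_j\cup W_{j+1}}\|-\eps^{2h}/r_j .
\]
By induction $r_j\ge\eps^{h/2}/2$, so the right side is at least half its first term. Therefore
\begin{equation}\label{chain}
D(W_0\cup\dots\cup W_{j+1})-D(W_0\cup\dots\cup W_j)\le d_h(\min W_{j+1})+1 .
\end{equation}
For a power of two $h\ge2$ and $x\in h\Z$, call $(x,h)$ \emph{bad} if $D([x-h,x+h))>\lambda h/4$. Applying \eqref{chain} to four blocks of length $h/2$ gives
\begin{equation}\label{halve}
d_h(x)\le\begin{cases}d_{h/2}(x)+d_{h/2}(x+h/2)+2&\text{if $(x,h)$ is not bad},\\ 2\lambda h&\text{in any case.}\end{cases}
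\end{equation}
Apply \eqref{chain} with $h=\ell$, and then iterate \eqref{halve}, stopping at bad pairs and at $h=1$. All intervals that occur lie in double blocks of $\Lambda$, so the bad pairs have $\lambda h<4t$. We obtain
\[
D(\Lambda)\le t+3|\Lambda|+\sum_{(x,h)\text{ bad}}2\lambda h+\sum_xd_1(x).
\]

By Corollary \ref{c:cover} with $s=h/8$, each bad $(x,h)$ lies within distance $2h$ of a visit of the orbit to one of $m$ arcs of length $2e^{-\lambda h/(16m)}$. Each visit accounts for at most five $x\in h\Z$. Lemma \ref{l:count}, with $u=\lambda h$ and $T=4t$, bounds the first sum by $80mt+O(|\Lambda|)$.

For the second sum, let $f_x=v(\theta+x\alpha)-E$ and $\phi(x)=\min(t,-\log|f_x|)$. By \eqref{transfer}, $\|A_{[x-1,x]}\|\ge|f_{x-1}f_x|/2$, so $d_1(x)\le1+\phi(x-1)+\phi(x)$. Also
\[
\phi(x)\le1+\sum_{u=2^j\le t}u\,\mathbf 1\{|f_x|\le e^{-u}\}.
\]
By \eqref{sublevel} and Lemma \ref{l:count}, the second sum is at most $4mt+O(|\Lambda|)$.
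\end{proof}

\subsection{The inductive proposition}

Fix $\sigma=(6400m^3)^{-1}$ and $\eta=\sigma^{(m+1)^2+1}$, and require $K\ge\eta^{-2}$.

\begin{prop}[Descent]\label{p:descent}
Let $s\ge1/\eta$, and suppose $\nu_{s'}(E)\le m$ for $1/8\le s'\le s/2$. If there is a $(Ks,\eps^s)$-null $k$-tuple at $E$, then there is an $(s,\eps^{2\eta s})$-null $k$-tuple at $E$.
\end{prop}

\begin{proof}
Let $(z_1,\dots,z_k)$ be the given tuple, with $k\ge1$.

\emph{Step 1: clustering.} Let $O_i=\{z_i+n\alpha:|n|\le2Ks\}$. There are fewer than $(m+1)^2$ distances $\dist(O_i,O_j)$. Hence we can choose $u\in\{\sigma^js:1\le j\le(m+1)^2\}$ such that none of them lies in $(\eps^u,\eps^\tau]$, where $\tau=\sigma u\ge\eta s$. Join $i$ to $j$ when the distance is at most $\eps^u$.

Fix a connected component $S$, with $k'$ elements. Moving along a spanning tree, choose $n_i$ and $x_i\equiv z_i-n_i\alpha$ so that $\bx=\{x_i:i\in S\}$ has diameter at most $m\eps^u$ and $\bigcup_S[n_i-2Ks,n_i+2Ks]$ is an interval. Let $\ell$ be a power of $2$ with $s/2<(5m+1)\ell\le s$. Let $\Lambda$ be the union of the blocks of length $\ell$ inside that interval. It contains each $[n_i-Ks,n_i+Ks]$, so
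\begin{equation}\label{smallA}
\|A_\Lambda[\by]\|\lesssim\eps^s\qquad(\emptyset\ne\by\subset\bx).
\end{equation}
The sets $\bx+n\alpha$, $n\in\Lambda$, are at mutual distance at least $\rho:=\eps^\tau/2$, because $|\Lambda|=O(s)$. They lie within $m\eps^u$ of $\bigcup_SO_i$. So they are also at distance at least $\rho$ from the corresponding sets of every other component.

\emph{Step 2: factorization.} Relabel $\bx$ as $x_0,\dots,x_{k'-1}$. Call a double block of $\Lambda$ \emph{deep} if its defect at the phase $x_0$ exceeds $\lambda\tau$, and \emph{shallow} otherwise. By Corollary \ref{c:cover} at scale $\tau/2$, at most $5m$ double blocks are deep.

Let $\Lambda_1,\dots,\Lambda_q$ be the unions of the maximal runs of deep or of shallow double blocks. Then $q\le10m+1$, and consecutive runs overlap in exactly one block. The deep runs are disjoint and have length at most $s$. By Lemma \ref{l:defect}, each shallow run satisfies
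\begin{equation}\label{shallow}
\|A_{\Lambda_a}(x_0)\|\ge\gamma:=\eps^{200m\tau}=\eps^{u/(32m^2)}.
\end{equation}

Choose any entry $f_a$ of each $A_{\Lambda_a}$, and apply \eqref{binet} at each overlap. This shows that $f_1\cdots f_q$ equals an entry of $A_\Lambda$ times a product of entries of the matrices of the overlaps, up to an error of $C^m$-norm $\lesssim\eps^{2\ell}\le\eps^u$.

For a function $f$ define the polynomial $Jf=\sum_{j<k'}f[x_0,\dots,x_j]T^j$. A divided difference of order less than $m$ is Lipschitz in its nodes. So the Leibniz rule shows that $J$ is multiplicative modulo $T^{k'}$, up to errors $\lesssim\eps^u$ for the functions at hand. With \eqref{smallA}, we conclude that
\begin{equation}\label{lowcoeff}
\text{the coefficients of $1,T,\dots,T^{k'-1}$ in }Jf_1\cdots Jf_q\text{ are }\lesssim\eps^u .
\end{equation}

\emph{Step 3: distributing the zeros.} Let $k_a$ be the least $j<k'$ with $\|A_{\Lambda_a}[x_0,\dots,x_j]\|\ge\gamma$, and put $k_a=k'$ if there is none. We claim that $\sum_ak_a\ge k'$.

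Otherwise, choose the entries so that the coefficient of $T^{k_a}$ in $Jf_a$ has size at least $\gamma/2$. Let $r=\eps^{u/k'}$, and let $\|p\|_r$ be the size of the largest coefficient of $p(rT)$. By compactness, $\|\prod p_a\|_r\ge c_m\prod\|p_a\|_r$ for at most $10m+1$ polynomials of degree at most $m$. Hence \eqref{lowcoeff} gives
\[
\gamma^qr^{k'-1}\lesssim\eps^u+r^{k'}=2r^{k'},\qquad\text{so}\qquad\gamma^q\lesssim\eps^{u/(m+1)}.
\]
But $\gamma^q\ge\eps^{u/(2m+2)}$. This proves the claim.

By \eqref{shallow}, $k_a=0$ for the shallow runs. Decrease the other $k_a$ until their sum is $k'$, and put $\bx_a=\{x_0,\dots,x_{k_a-1}\}$. Then $\|A_{\Lambda_a}[\by]\|\le2\gamma$ for all nonempty $\by\subset\bx_a$. Indeed, this holds by definition for initial segments of $\bx_a$. Any other $\by$ has at most $m$ nodes, so the Lipschitz bound applies.

Translate each deep run to contain $0$, and shift its nodes accordingly. Collect these pieces over all components. By Step 1, Lemma \ref{l:assemble} applies and gives an $(s,C\gamma\rho^{-m})$-null $k$-tuple. Finally, $C\gamma\rho^{-m}\le\eps^{2\tau}\le\eps^{2\eta s}$.
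\end{proof}

\begin{thm}\label{t:nu}
For small $\mathcal U$ and $\eps_0$, we have $\nu_s(E)\le m$ for all $s\ge1/8$ and all $E$. Moreover,
\begin{equation}\label{usc}
\nu_s(E)\le\nu_{s'}(E')\qquad\text{whenever }1\le s'\le\eta s\text{ and }|E-E'|\le\eps^{2\eta s}.
\end{equation}
\end{thm}

\begin{proof}
We first treat $1/8\le s\le1/\eta$. If the bound failed, there would be $(K/\eta,\eps^{1/8})$-null $(m+1)$-tuples along a sequence with $\eps\to0$ and $v\to v_0$ in $C^m$. Pass to a subsequence on which the energies, frequencies and tuples converge, to $E$, $\alpha\in\mathcal F_B$ and $(z_i)$.

Let $S$ consist of the indices of those $z_i$ that lie on one orbit $x+\alpha\Z$. Choose the shifts so that all nodes indexed by $S$ tend to $x$. In the limit, $\prod_{n\in\Lambda}(v_0(\cdot+n\alpha)-E)$ vanishes at $x$ to order at least $|S|$, for some $\Lambda$. Thus $v_0-E$ has at least $|S|$ zeros on this orbit. Summing over the orbits gives $m+1$ zeros, a contradiction.

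For larger $s$, Proposition \ref{p:descent} and induction give $\nu_s(E)\le\nu_{\eta s}(E)\le m$. The same proposition gives \eqref{usc} for $\eta^2s\le s'\le\eta s$, and the general case follows by iteration.
\end{proof}

\begin{proof}[Proof of the bound on $L$]
Let $e_h=h^{-1}\int d_h(0)\,d\theta$ for $h$ a power of $2$. Then $e_h\to\lambda-L(E)$, and $e_1=O(1)$ by \eqref{sublevel}. Integrating \eqref{halve} and using Corollary \ref{c:cover},
\[
e_h\le e_{h/2}+2/h+4\lambda m(4h+1)\eps^{h/(16m)}.
\]
Summing over $h$ gives $\lambda-L(E)\le C$.
\end{proof}

\section{Slopes of Rellich functions}

A \emph{$\delta$-quasimode} at $(\theta,E)$ is a finitely supported real unit vector with $\|(H(\theta)-E)\psi\|\le\delta$. If it is supported in $[a+1,b-1]$, then all four determinants in \eqref{transfer} have size at most $\delta$, so
\begin{equation}\label{quasi}
\|A_{[a,b]}(\theta,E)\|\le2\delta .
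\end{equation}
From now on $M=6m$, and $h$ is a large integer.

\subsection{Constructing quasimodes}

Call a site $x$ \emph{regular} if $\|A_{[x-h,x+h]}\|>\eps^{h/4}$. By Corollary \ref{c:cover}, any $5mh$ consecutive sites include a regular one. At a regular site, one of the four determinants in \eqref{transfer} has size at least $\eps^{h/4}/2$. If $\psi$ solves $H\psi=E\psi$ on $[x-h,x+h]$, then \eqref{cramer} and the Poisson formula give
\[
|\psi(x)|,\ |\psi(x+1)|\le\eps^{h/2}\max_{|n-x|\le h+1}|\psi(n)|.
\]
Consequently, for regular sites $x<x'$ and a solution $\psi$ on $[x-h,x'+h]$,
\begin{equation}\label{cut}
\|(H-E)(\psi\mathbf 1_{(x,x']})\|\le\eps^{h/2}\max\{|\psi(n)|:x-h-1\le n\le x'+h+1\}.
\end{equation}
Cutting on both sides of a given site, we obtain the following.

\begin{lem}\label{l:chop}
If $H(\theta)\psi=E\psi$ and $|\psi(y)|>\eps^{h/4}\max_{|n-y|\le Mh}|\psi(n)|$, then there is an $\eps^{h/4}$-quasimode at $(\theta,E)$ supported in $[y-Mh,y+Mh]$.
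\end{lem}

Both signs of the slope occur at every energy in the spectrum.

\begin{lem}\label{l:signs}
Let $E\in\Sigma$ and $\delta=\eps^{h/4}$. For each sign there are a phase $\theta_\pm$ and a $\delta$-quasimode $\psi_\pm$ at $(\theta_\pm,E)$, supported in $[1,Mh]$, with $\pm\langle\psi_\pm,V'\psi_\pm\rangle\ge-\delta$.
\end{lem}

\begin{proof}
Suppose this fails for the sign $+$; the other case is symmetric. Then at every phase, every $\phi$ supported on $Mh$ consecutive sites satisfies
\begin{equation}\label{mourre}
\langle\phi,V'\phi\rangle+\delta\|\phi\|^2\le\delta^{-2}\|(H-E)\phi\|^2 .
\end{equation}
Let $(\bE_j,\psi_j)$ be a normalized eigenpair of $H^{[1,n]}$ with $|\bE_j-E|\le\eps^h$. Cut $\psi_j$ at sites that are regular for the energy $\bE_j$, with gaps between $h$ and $Mh$. Take the first and last cuts at distance between $h+1$ and $Mh$ from the boundary. By \eqref{cut}, the inner pieces $\phi_i$ satisfy $\sum_i\|(H-E)\phi_i\|^2\le C\eps^h$. Summing \eqref{mourre} gives
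\[
\bE_j'+\delta/2\le\|\Pi\psi_j\|^2,
\]
where $\Pi$ is the restriction to the first and last $Mh$ sites.

Let $0\le g\le1$ be continuous and supported within $\eps^h$ of $E$, with $g(E)=1$. Multiply by $g(\bE_j)$, sum over $j$ and integrate in $\theta$. Since $\int_\T g(\bE_j)\bE_j'\,d\theta=0$, we get
\[
\frac\delta2\int_\T\operatorname{tr}g(H^{[1,n]})\,d\theta\le2Mh .
\]
The left side grows linearly in $n$, because $E$ is in the support of the density of states. This is a contradiction.
\end{proof}

\subsection{Critical points are rare}

Call $(\theta,E)$ \emph{$\delta$-critical} for $\Lambda$ if $\|A_\Lambda(\theta,E)\|\le2\delta$ and there are unit vectors $\psi_\pm\in\R^\Lambda$ with
\[
\|(H^\Lambda(\theta)-E)\psi_\pm\|\le\delta,\qquad\pm\langle\psi_\pm,V'\psi_\pm\rangle\ge-\delta .
\]

\begin{prop}\label{p:sard}
There is $c=c(m)>0$ such that, for all large $s$ and $|\Lambda|\le\sqrt K s$, the set of $\eps^s$-critical points for $\Lambda$ has projections of measure at most $\eps^{cs}$ on both axes. The threshold for $s$ does not depend on $\alpha\in\mathcal F_B$.
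\end{prop}

\begin{proof}
The sum $S_j=\bE_1+\dots+\bE_j$ is the minimum of $\operatorname{tr}(QH^\Lambda)$ over orthogonal projections $Q$ of rank $j$. Hence $S_j''\le|\Lambda|$. Since $\int_\T S_j''=0$,
\begin{equation}\label{bv}
\int_\T|\bE_j''|\,d\theta\le4|\Lambda| .
\end{equation}
Call $\theta$ \emph{$r$-tame} if $\int_{\theta-r}^{\theta+r}\sum_j|\bE_j''|\le\sqrt r$. By \eqref{bv}, the other phases are covered by at most $4|\Lambda|^2r^{-1/2}$ arcs of length $4r$.

Put $r=\eps^{s/4}$. We claim that if $(\theta,E)$ is critical and $\theta$ is $r$-tame, then for some $j$,
\begin{equation}\label{flat}
|\bE_j(\theta)-E|\le r^2,\qquad|\bE_j'(\theta)|\le2\sqrt r .
\end{equation}
Let $\bE_j(\theta)$ be the lowest eigenvalue in $[E-r^2,E+r^2]$. Project $\psi_\pm$ onto this spectral window and normalize, obtaining $\phi_\pm$. Then $\|\phi_\pm-\psi_\pm\|\le2r^2$, so $\pm\langle\phi_\pm,V'\phi_\pm\rangle\ge-r^2$. Test $S_j(\theta\pm r)$ with the span of $\phi_\mp$ and the first $j-1$ eigenvectors at $\theta$. This gives
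\[
S_j(\theta\pm r)\le S_j(\theta)\pm rS_{j-1}'(\theta)+(|\Lambda|+3)r^2 .
\]
Tameness gives $S_j(\theta\pm r)\ge S_j(\theta)\pm rS_j'(\theta)-r^{3/2}$, and \eqref{flat} follows.

\emph{Energies.} Since Rellich functions are Lipschitz, the phases that are not $r$-tame contribute a set of energies of measure $\lesssim\sqrt r$. Next, split $\T$ into $O(1/r)$ arcs of length at most $r$. On an arc containing a tame point that satisfies \eqref{flat}, we have $|\bE_j'|\le3\sqrt r$. Such an arc contributes measure $\lesssim r^{3/2}$. The total is $\lesssim\sqrt r$.

\emph{Phases.} Fix $j$, and let $Z_0$ be the set of phases of critical points that satisfy \eqref{flat}. Put $r_0=r$ and $r_i=r_{i-1}^{1/8}$. For $1\le i\le m$, let $Z_i$ consist of the $r_i$-tame $\theta\in Z_{i-1}$ for which some $\theta'\in Z_{i-1}$ has $r_i^2\le|\theta-\theta'|\le r_i$. In any arc of length $r_i$, the tame points of $Z_{i-1}\setminus Z_i$ form a set of diameter at most $r_i^2$. Hence $|Z_{i-1}\setminus Z_i|\lesssim\sqrt{r_i}$. It remains to show that $Z_m$ is empty.

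We prove by induction that
\begin{equation}\label{jets}
\|(\partial_\theta^iA_\Lambda)(\theta,\bE_j(\theta))\|\lesssim\sqrt{r_i}\qquad(\theta\in Z_i,\ 0\le i<m).
\end{equation}
The case $i=0$ is clear. Let $\theta\in Z_i$ with $1\le i\le m$, let $\theta'$ be as in the definition, and put $E=\bE_j(\theta)$. Tameness and \eqref{flat} give $|\bE_j(\theta')-E|\le3\sqrt{r_i}\,|\theta'-\theta|$. Apply \eqref{jets} for $i-1$ at $\theta$ and at $\theta'$. It follows that the mean of $\partial_\theta^iA_\Lambda(\cdot,E)$ between $\theta$ and $\theta'$ has norm
\[
\lesssim\sqrt{r_{i-1}}/r_i^2+\sqrt{r_i}\lesssim\sqrt{r_i}.
\]
For $i<m$ this derivative is Lipschitz, and \eqref{jets} follows.

For $i=m$, let $\tilde v$ be the mean of the translates $v(\cdot+y)$ for $y$ between $0$ and $\theta'-\theta$. For large $s$ we have $\tilde v\in\mathcal U$. The derivatives of $\tilde v$ of order less than $m$ are within $r_m$ of those of $v$. Also, $\partial_\theta^mA_\Lambda$ is an affine function of the values of $v^{(m)}$, with coefficients that are polynomials in the lower derivatives. So the transfer matrix $\tilde A_\Lambda$ of $\tilde v$ satisfies $\|\partial_\theta^i\tilde A_\Lambda(\theta,E)\|\lesssim\sqrt{r_m}$ for all $i\le m$.

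By Lemma \ref{l:assemble}, $m+1$ copies of a translate of $\theta$ form a $(|\Lambda|,r_m^{1/4})$-null tuple for $\tilde v$. For large $K$ this contradicts Theorem \ref{t:nu}.
\end{proof}

\section{Localization and Cantor spectrum}

\subsection{Cantor spectrum}

The density of states has no atoms, so its support $\Sigma$ has no isolated points. Suppose that $\Sigma$ contains an open interval $J$. Let $k$ be the minimum of $\nu_s(E)$ over $E\in J$ and $s\ge1$. By \eqref{usc}, after shrinking $J$ we have
\begin{equation}\label{stable}
\nu_s(E)=k\qquad\text{for all $E\in J$ and all large $s$.}
\end{equation}
We will derive a contradiction. All energies below stay in a compact subinterval of $J$. Fix the constants
\[
T=12(m+1)(m+2),\quad T_1=2(T+3)^{5m},\quad T_2=2TT_1,\quad T_3=10^3m^2T_2,
\]
and put $r=r_h=\eps^{2h/T_3}$.

\subsubsection{Frames}

An \emph{$h$-frame} at $(\theta_0,E_0)$ with center $x$ is an interval $\Lambda$, split into consecutive intervals $\Lambda_l,\Lambda_c,\Lambda_r$, such that for some $n\in[h,T_1h]$,
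\[
[x-h,x+h]\subset\Lambda_c,\quad|\Lambda_c|\le3n,\quad|\Lambda_l|,|\Lambda_r|\ge Tn,\quad\Lambda\subset[x-2Tn,x+2Tn],
\]
and such that $|P_{\Lambda_l}|,|P_{\Lambda_r}|\ge\eps^{h/T_3}$ on the square $\mathcal Q$ of radius $2r$ about $(\theta_0,E_0)$.

Frames exist at every point and with every center, say $x=0$. Take a power of two $\ell\in(h,2h]$, and put $t=\lambda h/(200mT_3)$. By Corollary \ref{c:cover}, at most $5m$ double blocks in $[-T_2h,T_2h]$ have defect above $t$. So for one of the numbers $n=(T+3)^j\ell$, $0\le j\le5m$, neither $[n,(T+3)n)$ nor $[-(T+3)n,-n)$ contains such a double block. By Lemma \ref{l:defect}, both intervals have defect at most $\lambda h/(2T_3)+O(h)$. By \eqref{transfer}, after removing at most one site from each end, their determinants have size at least $2\eps^{h/T_3}$. The required bound on $\mathcal Q$ follows from the Lipschitz estimate.

A frame has the following properties on $\mathcal Q$.

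\begin{enumerate}
\item[(F1)] \emph{A normalized eigenvector of $H^\Lambda$ with $(\theta,E)\in\mathcal Q$ is an $\eps^h$-quasimode.} Apply \eqref{cramer} and the Poisson formula on $\Lambda_l$ and $\Lambda_r$.

\item[(F2)] \emph{$A_\Lambda=P_\Lambda U+Q$, where the $C^m$-norms of $U$ and $Q$ in $\theta$ are at most $\eps^{-n}$ and $\eps^{Tn}$.} Insert the identity
\[
W=\frac{We_1e_1^\top W+(\det W)\,e_2e_2^\top}{W_{11}}
\]
for $W=A_{\Lambda_l}$ and $W=A_{\Lambda_r}$ into $A_\Lambda=A_{\Lambda_r}A_{\Lambda_c}A_{\Lambda_l}$. This gives $U=A_{\Lambda_r}e_1e_1^\top A_{\Lambda_l}/(P_{\Lambda_l}P_{\Lambda_r})$, and each remaining term carries a factor at most $\eps^{2Tn}$.

\item[(F3)] \emph{$|P_\Lambda|\ge\eps^{4n}\dist(E,\spec H^\Lambda)$, and an eigenvalue inside $\mathcal Q$ is at distance at least $\eps^{5n}$ from all others.} The first bound is \eqref{cramer} at the endpoints of $\Lambda_c$. It gives $|\partial_EP_\Lambda|\ge\eps^{4n}$ at such an eigenvalue, while $|\partial_E^2P_\Lambda|\le|\Lambda|^2$. (Compare the separation lemma of \cite{FSW}.)
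\end{enumerate}

An \emph{$h$-branch} at $(\theta_0,E_0)$ is a Rellich function $\bE$ of an $h$-frame with $|\bE(\theta_0)-E_0|\le r^{10m}$. We consider it on $I=[\theta_0-r,\theta_0+r]$.

\begin{lem}\label{l:monotone}
Under \eqref{stable}, each $h$-branch satisfies, with one fixed sign,
\begin{equation}\label{rise}
\pm\bigl(\bE(y)-\bE(y')\bigr)\ge(y-y')^{9m}-\eps^h\qquad\text{for all }y'<y\text{ in }I.
\end{equation}
\end{lem}

We call the branch \emph{rising} or \emph{falling} according to the sign. It cannot be both.

\begin{proof}
We may assume the center is $0$. Put $R=\eps^{6n}$.

\emph{Step 1: an extremum would be one more zero.} We claim that for $y_1<y_2<y_3$ in $I$, the value $\bE(y_2)$ is within $R$ of the interval between $\bE(y_1)$ and $\bE(y_3)$.

Suppose it is more than $R$ below that interval; the other case is symmetric. Then $\bE$ attains its minimum over $[y_1,y_3]$ at a point $z$ with $[z-R,z+R]\subset[y_1,y_3]$. Put $\omega=R^{m+1}$, $E'=\bE(z)-\omega$ and $f=P_\Lambda(\cdot,E')$. By (F3),
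\[
|f|\ge\omega^2\text{ on }[z-R,z+R],\qquad|f(z)|\le\omega .
\]
By \eqref{stable} and Proposition \ref{p:descent}, there is an $(N,\eps^{Tn})$-null $k$-tuple at $E'$, where $N=Tn/\eta$. We show that adjoining $z$ gives an $(N,\eps^n)$-null tuple. For $K\ge T/\eta$ this means $\nu_n(E')>k$, contrary to \eqref{stable}.

Consider a divided difference of $A_{\Lambda^*}$ as in the definition of nullity. If it does not involve the new point, it is at most $\eps^{Tn}|\Lambda^*|^{m+1}$. Using \eqref{recursion} at the cost of a factor $(2/R)^m$, and then translating, it suffices to estimate $A_{\Lambda^*}[z,\by]$ where $\Lambda^*\supset\Lambda$ and the old nodes $\by$ lie within $R$ of $z$.

Multiply (F2) by the transfer matrices of the two components of $\Lambda^*\setminus\Lambda$, to get $A_{\Lambda^*}=fU^*+Q^*$. Apply the Leibniz rule to $U^*=(A_{\Lambda^*}-Q^*)/f$. For nonempty $\by'\subset\by$,
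\[
\|U^*[\by']\|\lesssim\eps^{Tn}\omega^{-2m-2}|\Lambda^*|^{m+1}\le\omega|\Lambda^*|^{m+1}.
\]
In the Leibniz expansion of $(fU^*)[z,\by]$, the first term is $f(z)U^*[z,\by]$, and every other term contains some $U^*[\by']$. Hence $\|A_{\Lambda^*}[z,\by]\|\lesssim\omega\eps^{-n}|\Lambda^*|^{m+1}$. Since $R^{-m}\omega\eps^{-n}=\eps^{5n}$, the claim follows.

\emph{Step 2: the branch is not flat.} Suppose $\bE(\theta_0-r)\le\bE(\theta_0+r)$; the other case gives the other sign. By Step 1, $\bE(y')\le\bE(y)+2R$ whenever $y'<y$. So the oscillation of $\bE$ on $[y',y]$ is at most $\bE(y)-\bE(y')+4R$.

Put $\varrho=y-y'$ and $\eps^{3s}=\varrho^{9m}$. If $\varrho^{9m}\le\eps^{2h}$, then \eqref{rise} is already proved. Otherwise it suffices to show that the oscillation exceeds $\eps^{3s}$. If it did not, (F2) would give $\|A_\Lambda(\cdot,\bE(y))\|\le\eps^{2s}$ on all of $[y',y]$. Corollary \ref{c:cover} would then give $\varrho\lesssim\eps^{s/(2m)}=\varrho^{3/2}$. This is false, because $\varrho\le2r$.
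\end{proof}

\subsubsection{A crossing that cannot open}

Say that there is an \emph{$h$-crossing} at $(\theta_0,E_0)$ with centers $x_\pm$ if at that point there are a rising $h$-branch $\bE_+$ with center $x_+$ and a falling $h$-branch $\bE_-$ with center $x_-$. By \eqref{rise}, the two graphs then meet at a point $(\theta_1,E_1)$ within $r/2$ of $(\theta_0,E_0)$.

\emph{A crossing exists.} Let $h_0$ be large, $h=Mh_0$ and $\delta=\eps^{h_0/4}$. By Proposition \ref{p:sard}, we can choose $E_0$ in the middle third of $J$ so that no $(\theta,E_0)$ is $3\delta$-critical for any interval of length at most $3T_2h$. Here only $O(h)$ intervals need be considered, by translation invariance.

Take $\psi_\pm$ from Lemma \ref{l:signs} at scale $h_0$. Since orbits are dense, we can translate them so that they are $2\delta$-quasimodes at a common point $(\theta_0,E_0)$, supported in $[x_\pm-h,x_\pm+h]$, with $\pm\langle\psi_\pm,V'\psi_\pm\rangle\ge-2\delta$. Choose $h$-frames there with centers $x_\pm$. They have Rellich functions with $|\bE_\pm(\theta_0)-E_0|\le2\delta\le r^{10m}$.

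For $|\theta-\theta_0|\le\delta$ we must have $\pm\bE_\pm'(\theta)>3\delta$. Otherwise $\psi_\pm$, the eigenvector of $\bE_\pm$ and \eqref{quasi} would make $(\theta,E_0)$ a $3\delta$-critical point. Since $3\delta^2>\eps^h$, Lemma \ref{l:monotone} shows that $\bE_+$ is rising and $\bE_-$ is falling.

\emph{A crossing persists.} Given an $h$-crossing, put $h'=2T_2h$ and $r'=r_{h'}$. Let $\Lambda'$ be any $h'$-frame at $(\theta_1,E_1)$ that contains the frame of $\bE_+$. We show that $\Lambda'$ has a rising branch.

Put $\varrho=(r')^{11m}$ and $y_i=\theta_1+i\varrho$ for $0\le i\le|\Lambda'|$. By (F1), each $\bE_+(y_i)$ is within $\eps^h$ of an eigenvalue of $H^{\Lambda'}(y_i)$. Two of these eigenvalues, say at $y_i<y_j$, belong to the same Rellich function $\mathbf F$. Since $\varrho^{9m}\ge\eps^{h/2}$, we get
\[
\mathbf F(y_j)-\mathbf F(y_i)\ge\varrho^{9m}-3\eps^h>\eps^{h'},\qquad|\mathbf F(\theta_1)-E_1|\le|\Lambda'|\varrho+\eps^h\le(r')^{10m}.
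\]
So $\mathbf F$ is an $h'$-branch, and it is rising by Lemma \ref{l:monotone}. The same argument applies to $\bE_-$. Hence there is an $h'$-crossing at $(\theta_1,E_1)$ with the same centers.

\begin{proof}[Proof of Cantor spectrum]
Iterate the last step. The energies move by a total of $O(r)$, so they stay inside $J$. The centers are fixed, so eventually a single frame $\Lambda'$ contains both previous frames. It then has a rising branch and a falling branch. These are distinct Rellich functions of $H^{\Lambda'}$ whose graphs meet. This contradicts the simplicity of the eigenvalues.
\end{proof}

\subsection{Localization}

Put $\delta=\eps^{h/4}$, $N=Mh+2$ and $\Lambda=[-N,N]$. Call $\theta$ \emph{$(h,x)$-double resonant} if, for some $E\in\Sigma$, there are $\delta$-quasimodes at both $(\theta,E)$ and $(\theta+x\alpha,E)$ supported in $(-N,N)$. In that case the Rellich functions of $H^\Lambda$ satisfy
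\begin{equation}\label{double}
|\bE_j(\theta)-E|\le\delta,\qquad|\bE_k(\theta+x\alpha)-E|\le\delta\qquad\text{for some }j,k.
\end{equation}

\begin{lem}\label{l:criterion}
Let $R_h\ge3Mh$ be an increasing sequence. Suppose that, for all large $h$, the phase $\theta$ is not $(h,x)$-double resonant for any $R_h\le|x|\le3R_{h+1}$. Then $H(\theta)$ is Anderson localized.
\end{lem}

\begin{proof}
By Schnol's theorem, it suffices to show that a nonzero solution of $H(\theta)\psi=E\psi$ with $E\in\Sigma$ and $|\psi(n)|\le C(1+|n|)$ decays exponentially. For large $h$, Lemma \ref{l:chop} applies at $y=0$ or $y=1$. By hypothesis it therefore cannot apply at any $x$ with $R_h\le|x|\le3R_{h+1}$. For these $x$,
\[
|\psi(x)|\le\eps^{h/4}\max_{|n-x|\le Mh}|\psi(n)| .
\]
Given a large $|x|$, choose $h$ with $2R_h\le|x|\le2R_{h+1}$, and iterate this bound $\lfloor|x|/(2Mh)\rfloor$ times. We get $|\psi(x)|\le C|x|\eps^{|x|/(16M)}$.
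\end{proof}

In each case we show that the excluded parameters at scale $h$ have measure at most $\eps^{ch}$. The Borel--Cantelli lemma, Fubini's theorem and Lemma \ref{l:criterion} then finish the proof.

\begin{proof}[Proof of 2(a)]
Take $R_h=3Mh$. Let $\theta$ be $(h,x)$-double resonant with energy $E$, and take $\theta_\pm,\psi_\pm$ from Lemma \ref{l:signs}. By \eqref{quasi}, Corollary \ref{c:cover}(1) with $s=h/10$ applies to the three phases $\theta$, $\theta+x\alpha$ and $\theta_+$. Two of them are within $\rho=\eps^{h/40}$ of each other after a shift by $n\alpha$ with $|n|\le2N$. These are not the first two, because $2N<|x|=O(h)$.

Hence a translate of $\psi_+$ is a $2\rho$-quasimode at $(\theta,E)$, supported in $(-20Mh,20Mh)$, with slope at least $-2\rho$. The same argument applies to $\psi_-$. So $(\theta,E)$ is $2\rho$-critical for $[-20Mh,20Mh]$, and Proposition \ref{p:sard} bounds the measure of such $\theta$.
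\end{proof}

\begin{proof}[Proof of 2(b)]
As in \cite{BG}, we use that a distant interval moves quickly with $\alpha$. Take $R=R_h=\delta^{-1/20}$, so that $3R_{h+1}\le R^2$. For $R\le|x|\le R^2$ and indices $j,k$, consider the function
\[
F(\theta,\alpha)=\bE_k(\theta+x\alpha;\alpha)-\bE_j(\theta;\alpha)\qquad\text{on }\T^2 .
\]
Let $\partial$ be either partial derivative. The proof of \eqref{bv} gives $\int|\partial^2F|\lesssim R^4$. Let $\chi$ be the truncation to $[-3\delta,3\delta]$. Integrating by parts,
\[
\int_{|F|<3\delta}(\partial F)^2=-\int\chi(F)\,\partial^2F\lesssim\delta R^4 .
\]
Thus, outside a set of $(\theta,\alpha)$ of measure $\lesssim\delta R^8$, for all $x,j,k$ the bound $|F|\le2\delta$ implies $|\partial_\theta F|,|\partial_\alpha F|\le1/R$.

Now $\partial_\theta F=\bE_k'-\bE_j'$ and $|\partial_\alpha F-x\bE_k'|\le N$. So outside that set, \eqref{double} forces $|\bE_j'(\theta)|\le(N+2)/R$. By \eqref{quasi}, $(\theta,E)$ is then $R^{-1/2}$-critical for $\Lambda$. Apply Proposition \ref{p:sard} for each $\alpha\in\mathcal F_B$.
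\end{proof}

\begin{proof}[Proof of 2(c)]
We use random variations of the potential, as in \cite{Chan,Chu}, and the monotonicity argument of \cite{St}. Let $0\le\phi\le1$ be smooth, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. With independent $\omega_{p,i}$ uniform on $[0,1]$, put
\[
w(\theta)=\sum_{p\ge2}2^{-(m+1)p}\sum_{i\bmod2^p}\omega_{p,i}\,\phi(2^p\theta-i).
\]
Its law has compact support in $C^m$.

Take $R_h=3Mh$, and fix any $v\in C^m$, $\theta$ and $R_h\le|x|\le3R_{h+1}$. The orbit segments $\theta+\Lambda\alpha$ and $\theta+(x+\Lambda)\alpha$ are at distance $\gtrsim1$. Choose $p=O(h)$ so that no bump of level $p$ meets both. At most $3|\Lambda|$ bumps of this level meet the second segment.

Raising all their coefficients by $t$ fixes $\bE_j(\theta)$ and raises $\bE_k(\theta+x\alpha)$ by at least $2^{-(m+1)p}t$. Integrating along these lines, the probability that $v+w$ satisfies $|\bE_j(\theta)-\bE_k(\theta+x\alpha)|\le2\delta$ for some $j,k,x$ is $\lesssim\delta$.

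Consider the Borel set of potentials for which this happens for infinitely many $h$, on a set of phases of positive measure. We have shown that all its translates are null for the law of $w$. Lemma \ref{l:criterion} applies to every $v\in\mathcal U$ outside it.
\end{proof}

\section{Delocalization with fewer derivatives}

We now prove Theorem \ref{t:sharp}. We arrange that a Rellich function vanishes to order $m$, and then flatten it by a perturbation that is small in $C^{m-1}$. Flattening at critical points was used by Wang--You \cite{WY} to make Lyapunov exponents discontinuous.

In this section $U=-v$ and $f^\pm=f(\cdot\pm\alpha)$. Constants $c,C$ may depend on everything except $\eps$, and $o(1)$ refers to $\eps\to0$. We use repeatedly that for Diophantine $\alpha$ the equation $\zeta-\zeta^-=f-\int f$ can be solved with a loss of derivatives depending only on $\tau$.

\subsection{Flattening a degenerate eigenvalue}

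\begin{prop}\label{p:flatten}
Given an even $m$ and $\kappa\ge1$, there is $n_0=n_0(m,\kappa,\tau)$ with the following property. Let $\Lambda_0\ni n_*$ be an integer interval and $\Lambda=\Lambda_0+[-n_0,n_0]$. Let $I$ be an interval centered at $0$ such that the arcs $\theta_0+2I+n\alpha$, $\dist(n,\Lambda)\le1$, are disjoint. Let $U=U_\eps$ be bounded in $C^\infty$, put $\mathsf M(t)=-H^\Lambda(\theta_0+t)$, and let $\mathsf M_*$ be $\mathsf M$ with the site $n_*$ deleted. Suppose that for small $\eps$:
\begin{enumerate}
\item[(i)] $U\ge c$ outside $\theta_0+\frac14I+\Lambda_0\alpha$;
\item[(ii)] $\mathsf M_*$ is positive definite and $\det\mathsf M_*\ge c\eps^\kappa$ on $I$;
\item[(iii)] $ct^m\le\det\mathsf M(t)\le Ct^m$ on $I$.
\end{enumerate}
Then there are smooth functions $U_1$ and $u>0$ with $\|U_1-U\|_{C^{m-1}}=o(1)$ and $\eps(u^++u^-)=U_1u$. If $U$ is even and the set $\theta_0+\Lambda\alpha$ is symmetric about $0$, then $U_1$ and $u$ can be taken even.
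\end{prop}

\begin{proof}
Put $h=\eps^{2\kappa m}$ and $\omega=h^{p}$. The exponent $p=p(m,\tau)$ is fixed in Step 3, and $n_0$ is chosen after it. All cutoffs are even in $t$. Call a positive function $F$ \emph{moderate} if $|\partial^j\log F|\le C_jh^{-(m+3)j}$ for all $j\ge1$. Sums, products, quotients and square roots of moderate functions are moderate.

\emph{Step 1: flattening.} By (ii), (iii) and interlacing, the lowest eigenvalue $\mu(t)$ of $\mathsf M$ satisfies $ct^m\le\mu\le C\eps^{-\kappa}t^m$. For $|t|\le3h$ it is separated from the other eigenvalues by $c\eps^\kappa$, so $|\mu^{(j)}|\le C_j\eps^{-\kappa j}$ there.

Let $0\le\chi\le1$ vanish on $[-1,1]$, equal $1$ outside $[-2,2]$, and satisfy $|\chi^{(j)}|\le C_j\chi(1+|\log\chi|)^{2j}$. The usual cutoff built from $e^{-1/x}$ does. Add $\omega$ to $U$ everywhere, and subtract $(1-\chi(t/h))\mu(t)$ at the points $\theta_0+t+n\alpha$, $n\in\Lambda$. Call the result $\tilde U$. Then
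\[
\|\tilde U-U\|_{C^{m-1}}\le\omega+Ch\eps^{-\kappa m}=o(1),\qquad|\partial^j\tilde U|\le C_jh^{-j}.
\]
The new matrix $\tilde{\mathsf M}$ has lowest eigenvalue $\tilde\mu=\omega+\chi(t/h)\mu$, which is moderate for $|t|\le3h$.

We claim that each $G_n=\tilde{\mathsf M}^{-1}(n,n)$ is moderate on $I$. For $|t|\ge2h$ we have $\tilde{\mathsf M}\ge ch^m$, so all principal minors are moderate. For $|t|\le3h$ the principal minors of $\tilde{\mathsf M}_*\ge c\eps^\kappa$ are moderate. So is $\det\tilde{\mathsf M}$, which is $\tilde\mu$ times the product of the other eigenvalues. Hence $G_{n_*}$ is moderate. For $n\neq n_*$, the Schur formula gives
\[
G_n=\tilde{\mathsf M}_*^{-1}(n,n)+\eps^2\,\tilde{\mathsf M}_*^{-1}(n,n_*\pm1)^2\,G_{n_*},
\]
and the claim follows from \eqref{cramer}. Note also that $1/G_{n_*}\le C\omega\eps^{-\kappa}$ for $|t|\le h$.

\emph{Step 2: two invariant graphs.} Given a positive function $g$ on $\T$, define $a>b>0$ by $a-b=g$ and $ab=\eps^2g/g^+$. Direct computation gives
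\begin{equation}\label{Ug}
a+\frac{\eps^2}{a^-}=b+\frac{\eps^2}{b^-}=U_g:=\sqrt{\frac{g^2}4+\frac{\eps^2g}{g^+}}+\sqrt{\frac{g^2}4+\frac{\eps^2g}{g^-}} .
\end{equation}
The same relations hold at interior sites of the finite matrix $\tilde{\mathsf M}$, with $g_n=1/G_n$ and with $\tilde U$ in place of $U_g$. There $a_n$ and $b_n$ are the solutions of the recursion $y_n=\tilde U_n-\eps^2/y_{n-1}$ given by the left and right Dirichlet conditions.

Let $\xi$ be a cutoff supported in $I$ and equal to $1$ on $\frac12I$. Define $g=\xi(t)/G_n(t)+(1-\xi(t))\tilde U$ at $\theta_0+t+n\alpha$ for $t\in I$ and $n\in\Lambda$, and $g=\tilde U$ elsewhere. Then $g$, $a$ and $b$ are moderate. We have $U_g=\tilde U$ when $t\in\frac12I$ and $n$ is an interior site of $\Lambda$.

At every other point, each of $g,g^+,g^-$ is bounded below and is within $o(1)$ in $C^{m-1}$ of the corresponding translate of $\tilde U$. For $t\notin\frac12I$ this follows from (i). For $n$ within distance one of an end of $\Lambda$, the Schur formula and (i) show that $\Lambda_0$ contributes at most $C\eps^{2n_0-2}\omega^{-1}h^{-(m+3)m}$ to the $C^{m-1}$-norm of $G_n$. This is $o(1)$ for large $n_0$. Hence $\|U_g-U\|_{C^{m-1}}=o(1)$.

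\emph{Step 3: passing between the graphs.} Let $\Phi=\log(a^-/b^-)$. Choose a bump function $\beta\ge0$ supported in $\theta_0+n_*\alpha+[-h,h]$, with $\int\beta=\int\Phi=O(\lambda)$ and $|\beta^{(j)}|\le C_j\lambda h^{-j-1}$. In the even case, average it with its reflection. Solve
\[
\zeta+\beta=\zeta^-+\Phi .
\]
The solution is unique up to a constant, and $\|\zeta'\|_{C^m}\le h^{-p'}$ with $p'=p'(m,\tau)$.

Put $S(\zeta)=(1+e^{-\zeta})^{-1}$ and $y=b+gS(\zeta)>0$. The map $y^-\mapsto U_g-\eps^2/y^-$ multiplies the ratio $(y-b)/(a-y)$ by $a^-/b^-$. Therefore
\[
U_1:=y+\eps^2/y^-=U_g+g\,\bigl(S(\zeta)-S(\zeta+\beta)\bigr).
\]
The last term is supported where $g\le C\omega\eps^{-\kappa}$. It is therefore $o(1)$ in $C^{m-1}$ once $p$ is large, uniformly in the free constant.

Computing the product $(y-b)(a-y)$ under the same map, and using $\int\log(ab)=2\log\eps$, gives
\[
2\int\log(\eps/y)=\int\log S'(\zeta+\beta)-\int\log S'(\zeta).
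\]
As the free constant tends to $\pm\infty$, the right side tends to $\mp\int\beta$. Choose the constant so that it vanishes. Then $y=\eps u^+/u$ for a smooth $u>0$, which is the required solution.

In the even case $g$ and $U_g$ are even, and $\Phi(-\theta)=\Phi(\theta+\alpha)$ because $\Phi$ is a function of $gg^-$. So $-(\zeta+\beta)(-\theta)$ solves the same equation as $\zeta$, and we choose the constant to make the two equal. Then $U_1$ is even, and the right side above vanishes since $S'$ is even. Finally, $u(\theta)$ and $u(-\theta)$ are positive continuous solutions of the same equation. Their ratio is monotone along orbits, hence constant, so $u$ is even.
\end{proof}

\subsection{Absolutely continuous spectrum}

We need the theorem of Dinaburg and Sinai \cite{DS} with few derivatives. Let $R_\rho$ be the rotation by $2\pi\rho$, and put
\[
\Omega_{\gamma'}=\{\rho:\ \|2\rho-n\alpha\|\ge\gamma'(1+|n|)^{-\tau}\text{ for all }n\in\Z\}.
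\]

\begin{lem}\label{l:kam}
Let $k>2\tau+\frac12$ be an integer. If $F:\T\to\mathfrak{sl}(2,\R)$ is small in $C^k$, depending only on $\gamma,\gamma',\tau$, and the cocycle $(\alpha,R_\rho e^F)$ has fibered rotation number $\rho\in\Omega_{\gamma'}$, then its iterates are bounded.
\end{lem}

\begin{cor}\label{c:ac}
For fixed $\eps$, the function $U_1$ of Proposition \ref{p:flatten} is a $C^\infty$-limit of functions $U_2$, even if $u$ is even, such that $H$ is partly delocalized throughout a $C^k$-neighborhood of each $U_2$.
\end{cor}

\begin{proof}
For small $t>0$ put
\[
\varphi=\arcsin\frac{t}{uu^+},\qquad U_2=\eps\,\frac{u^+\cos\varphi+u^-\cos\varphi^-}{u}.
\]
The unimodular transfer matrix at energy $0$ maps $\xi=(u,u^-e^{-i\varphi^-})^\top$ to $e^{i\varphi}\xi^+$. The real and imaginary parts of $\xi$ are independent. So the cocycle is smoothly conjugate to the rotation by $\varphi$, and hence to $R_{\rho_0}$ with $2\pi\rho_0=\int\varphi$. We may choose $t$ so that $\rho_0$ is a density point of some $\Omega_{\gamma'}$.

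Since $0\in\Sigma$, the rotation numbers of the energies in any small interval $J$ centered at $0$ fill an interval that meets $\Omega_{\gamma'}$ in positive measure. This persists under small perturbations of $U_2$. By Lemma \ref{l:kam}, all solutions are bounded at the corresponding energies, so $L=0$ there.

The density of states measure is $2|d\rho|$, so it gives these energies positive mass. The spectral measures are purely absolutely continuous where all solutions are bounded \cite{Sim}. By ergodicity, almost every $H(\theta)$ has absolutely continuous spectrum.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}

\emph{Part 1.} Let $m=2p$. For monic real quadratics $q_j$ and numbers $w_j>0$, put $P_0=1$, $P_1=q_1$ and $P_{j+1}=q_{j+1}P_j-w_j^2P_{j-1}$. We claim that they can be chosen so that $P_p=t^{2p}$, the polynomials $P_0,\dots,P_{p-1}$ are positive on $\R$, and the map $(q_1,\dots,q_p)\mapsto P_p$ into monic polynomials is a local diffeomorphism.

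This is clear for $p=1$. If it holds for $p$, then $P_{p-1}$ is a smooth function of $P_p$ near $t^{2p}$, where $P_{p-1}(0)=c>0$. Put $w_p^2=r^{2p+2}/c$, $q_{p+1}(ry)=r^2\tilde q(y)$ and $P_p(ry)=r^{2p}\tilde P(y)$. The equation $P_{p+1}=t^{2p+2}$ becomes
\[
\tilde q\tilde P=y^{2p+2}+1+O(r).
\]
At $r=0$ it has a solution with coprime positive factors, and multiplication is a local diffeomorphism at such a pair. The implicit function theorem proves the claim for $p+1$.

Choose $d_j>0$ with $d_jd_{j+1}w_j=1$. Let $U_0$ be a Morse function with $m$ critical points that equals $d_j^2t^2$ at $j\alpha+t$, for small $t$ and $1\le j\le p$, and is positive elsewhere. Take $\theta_0=0$, $\Lambda_0=[1,p]$, $n_*=p$, $\kappa=p$, and $I$ small.

The Schur complement of $\mathsf M$ onto $\Lambda_0$ differs from its restriction only by $O(\eps^2)$ terms in the first and last diagonal entries. So a perturbation of $U_0$ on $2I+\Lambda_0\alpha$, of size $o(1)$ in $C^\infty$, makes its diagonal entries equal to $\eps d_j^2q_j(t/\sqrt\eps)$ for $t\in I$. Its determinant is then a constant multiple of $t^m$, and its leading minors are positive multiples of $\eps^jP_j(t/\sqrt\eps)$. Thus (i)--(iii) hold. Apply Proposition \ref{p:flatten} and Corollary \ref{c:ac}.

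\emph{Part 2.} Let $\mathcal X$ be the set of even $C^3$ Morse functions with four critical points, whose minima are at $0$ and $\frac12$ and whose maxima are at $\pm z$. It is open in the Banach space of even $C^3$ functions. The smooth $v_0\in\mathcal X$ with $2z\equiv q\alpha$ for some $q\ge1$ are dense in it. Fix one, and shift the energy so that $U_0=-v_0$ has minimum $0$. Take $m=4$, $\theta_0=-z$, $\Lambda_0=[0,q]$, $n_*=q$, $\kappa=2q$, and $I$ small.

By symmetry, the Schur complement of $\mathsf M$ onto the sites $0$ and $q$ has the form
\[
\begin{pmatrix}f(t)&-w(t)\\-w(t)&f(-t)\end{pmatrix}.
\]
Here $w$ is even, $w\ge c\eps^q$ and $w=O(\eps^q)$ in $C^\infty$, while $f(t)=U_0(-z+t)+O(\eps^2)$. An even perturbation of $U_0$ on $\pm z+2I$, of size $o(1)$ in $C^\infty$, leaves $w$ unchanged and makes
\[
f(t)=U_0(-z+t)+w(0)-bt\quad(t\in I),\qquad b^2=w(0)\bigl(U_0''(z)-w''(0)\bigr).
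\]
Then $f(t)f(-t)-w(t)^2$ is even and vanishes to fourth order at $0$. It converges in $C^\infty$ to $U_0(-z+t)U_0(-z-t)$, so it is comparable to $t^4$ on $I$. Since $f(0)>0$, it follows that $f\ge c\eps^{2q}$. Thus (i)--(iii) hold.

As $\tau<5/4$, Corollary \ref{c:ac} applies with $k=3$. So for each $j$, the set of $v\in\mathcal X$ for which $H$ is partly delocalized at some $\eps<1/j$ contains an open dense subset of $\mathcal X$. By Baire's theorem these sets have a common point. \qed

\appendix
\section{Proofs of preliminaries}

\begin{proof}[Proof of Lemma \ref{l:count}]
Let $q$ be the largest continued fraction denominator of $\alpha$ with $q\le|\Lambda|$. Then $\|n\alpha\|\ge\|q\alpha\|\ge e^{-Bq}$ for $0<n\le|\Lambda|$. An arc with $|I_u|<e^{-Bq}$ is visited at most once, so these arcs contribute at most $2T$.

For the other arcs $u=O(q)$. Any $q$ consecutive points of the orbit are $1/(2q)$-separated. So $I_u$ is visited at most $(2|\Lambda|/q)(1+2q|I_u|)$ times. Multiplying by $u$ and summing over $u=O(q)$ gives $O(|\Lambda|)$.
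\end{proof}

\begin{proof}[Proof of Lemma \ref{l:kam}]
Choose $2\tau<s<k-\frac12$. Put $|F|_t=\sum_n(1+|n|)^t\|\hat F(n)\|$, using the Hilbert--Schmidt norm. Then $|F|_s\le C\|F\|_{C^k}$. Let $T_NF$ be the Fourier truncation of $F$ at order $N$, and let $F_0$ be the antisymmetric part of $\hat F(0)$. By the Diophantine conditions, the equation
\[
Y-R_\rho^{-1}Y^+R_\rho=T_NF-F_0
\]
has a solution with $|Y|_t\le CN^\tau|F|_t$. If $N^\tau|F|_0$ is small, then $e^{Y^+}R_\rho e^Fe^{-Y}=R_\rho e^{\tilde F}$, where
\[
\tilde F=F_0+(F-T_NF)+Q,\qquad|Q|_t\le CN^{2\tau}|F|_0|F|_t\quad(t=0,s).
\]
The rotation number is still $\rho$. Comparison with the constant rotation $R_\rho e^{F_0}$ forces $\|F_0\|\le C|\tilde F-F_0|_0$. Hence
\[
|\tilde F|_0\le C\bigl(N^{2\tau}|F|_0^2+N^{-s}|F|_s\bigr),\qquad|\tilde F|_s\le\bigl(1+CN^{2\tau}|F|_0\bigr)|F|_s .
\]
Fix $x$ with $1/s<x<1/(2\tau)$. If $|F|_0\le\delta$ is small and $|F|_s\le1$, the choice $N=\delta^{-x}$ gives $|\tilde F|_0\le\delta^{1+c}$, $|\tilde F|_s\le(1+\delta^c)|F|_s$ and $|Y|_0\le\delta^c$, for some $c>0$. Starting from small $|F|_s$, we can therefore iterate. The conjugacies converge uniformly, and the limit conjugates the cocycle to $R_\rho$.
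\end{proof}

\end{document}
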